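\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tp}{\widetilde{\varphi}}

\title{Quasi-isometric rigidity of the Basilica group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every quasi-isometry of the Basilica group lies at finite distance from an isomorphism between finite-index subgroups, and that a finitely generated group quasi-isometric to the Basilica group is commensurable to it modulo a finite normal subgroup. The same holds for all the generalised Basilica groups, among them the iterated monodromy group of Douady's rabbit, and no two of these groups are quasi-isometric. The proof starts from the approximation by truncated presentations that Genevois and Tessera used to study wreath products.
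\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
An infinitely presented group is the limit of the groups obtained by forgetting its long relations, and these truncations are often much more negatively curved than the group itself. In \cite{GTnote}, Genevois and Tessera turn this observation into restrictions on morphisms to wreath products. Their appendix points out that the idea goes further in two directions: coarse maps also lift to truncations, and some self-similar groups have truncations built from products of free groups. They use this to determine which nilpotent groups quasi-isometrically embed into the Grigorchuk group. For lamplighters over one-ended finitely presented groups, the same idea led them to a classification up to quasi-isometry \cite{GTlamp}.

\medskip \noindent
This raises the question of how much of a self-similar group can be recovered from its large-scale geometry. We answer it completely for the Basilica group and its generalisations. Fix integers $d,p \geq 2$ and set $X:=\{0,\ldots,d-1\}$. The \emph{generalised Basilica group} $B(d,p)$ is generated by the transformations $a_0, \ldots, a_{p-1}$ of $X^{\mathbb{N}}$ defined by
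$$(y\xi)^{a_0} = \left\{ \begin{array}{ll} (y+1) \xi & \text{if } y<d-1 \\ 0\, \xi^{a_{p-1}} & \text{if } y=d-1 \end{array} \right. \qquad (y\xi)^{a_i} = \left\{ \begin{array}{ll} 0\, \xi^{a_{i-1}} & \text{if } y=0 \\ y \xi & \text{if } y \neq 0 \end{array} \right.$$
for $1 \leq i \leq p-1$. In other words, $G=B(d,p)$ is specified by a morphism $G \to G \wr \mathbb{Z}/d\mathbb{Z}$. The group $B(2,2)$ is the \emph{Basilica group} of Grigorchuk and \.Zuk \cite{GZ}, the iterated monodromy group of $z^2-1$. It is torsion-free, infinitely presented and of exponential growth, and it was the first example of an amenable group that cannot be built from groups of subexponential growth by elementary operations \cite{GZ,BV}. The group $B(2,3)$ is the iterated monodromy group of Douady's rabbit \cite{BN}. Up to conventions, the whole family is studied in \cite{PR}. Our main result is the following.

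\begin{thm}\label{thm:Main}
Let $d,p,d',p' \geq 2$ and let $\varphi : B(d,p) \to B(d',p')$ be a quasi-isometry. Then $(d,p)=(d',p')$, and $\varphi$ lies at finite distance from an isomorphism between two finite-index subgroups.
\end{thm}

\paragraph{Groups with the same geometry.} The estimates in the proof depend only on the quasi-isometry constants. This allows us to identify all the groups quasi-isometric to $B(d,p)$.

\begin{thm}\label{thm:Groups}
A finitely generated group $\Gamma$ is quasi-isometric to $B(d,p)$ if and only if it has a finite normal subgroup $Q$ such that $\Gamma/Q$ and $B(d,p)$ have isomorphic finite-index subgroups.
\end{thm}

\paragraph{The quasi-isometry group.} Let $\mathrm{QI}(G)$ denote the group of quasi-isometries of $G$ modulo finite distance, and $\mathrm{Comm}(G)$ the abstract commensurator of $G$.

\begin{cor}\label{cor:QI}
For $G=B(d,p)$, the natural morphism $\mathrm{Comm}(G) \to \mathrm{QI}(G)$ is an isomorphism. This group contains with finite index the group $\mathcal{A}$ of all the automorphisms of the rooted tree $X^\ast$ whose sections at some level all belong to $G$. In particular, $\mathrm{QI}(G)$ is countable and amenable.
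\end{cor}

\paragraph{Earlier work.} The conclusion of Theorem~\ref{thm:Main} is the one obtained by Schwartz for non-uniform lattices in rank one Lie groups \cite{Schwartz}. The classical rigid families of amenable groups behave differently. Solvable Baumslag--Solitar groups \cite{FM} and lamplighters over $\mathbb{Z}$ \cite{EFW} have uncountable quasi-isometry groups, and a solvable wreath product can be quasi-isometric to a group that is not virtually solvable \cite{Dyubina}. For weakly branch groups such as $B(d,p)$, isomorphisms and commensurations are known to be induced by homeomorphisms of the boundary of the tree \cite{LN,Rover}. Finitely presented covers of the Basilica group are known to contain free subgroups \cite{Erschler}, and even to be large \cite{BGH}. We are not aware of any earlier description of the quasi-isometries of the Basilica group, or of the groups quasi-isometric to it.

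\paragraph{Strategy.} The proof has three steps. First, a quasi-isometry induces morphisms between the groups of relations, which we read modulo short relations as in \cite{GTnote,GTlamp}. A commutation argument in free groups shows that it respects the decomposition of an element into its sections. This is an analogue of the invariance of de Rham decompositions \cite{KKL}. Because $B(d,p)$ is not a branch group, its sections are not independent, and the pattern of dependencies determines the rooted tree (Section~\ref{section:Tree}).

\medskip \noindent
Second, these dependencies are linear equations between winding numbers in Schreier graphs. They force a quasi-isometry to act affinely on winding numbers, in the spirit of the action rigidity of \cite{Schwartz}. This does not yet give rigidity, since the error at each level is as large as the Schreier graph of that level. The missing ingredient is Lemma~\ref{lem:Log}: moving a distance $R$ along a cycle of a Schreier graph without winding at the smaller scales requires about $R \log R$ steps (Section~\ref{section:Winding}).

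\medskip \noindent
Third, the image of a geodesic under a Lipschitz map cannot afford this logarithm. It follows that cycles are sent close to cycles, which pins the quasi-isometry down (Section~\ref{section:Proof}).

\section{A few words about Basilica groups}\label{section:Basilica}

\noindent
The material of this section is essentially known; see \cite{GZ,BV,BN,PR} for the algebra and \cite{DDMN} for the Schreier graphs. We include proofs because we need to control lengths. Set $G:=B(d,p)$ and $\rho := d^{1/p}$. Indices of generators are read modulo $p$, and $c$ denotes constants depending only on $d$ and $p$.

\paragraph{Sections.} Let $F$ be the free group on $a_0, \ldots, a_{p-1}$ and $N$ the kernel of $F \twoheadrightarrow G$. Both $F$ and $G$ carry the word metric $\dist(x,y)=\|x^{-1}y\|$ and act on the right on the rooted tree $X^\ast$ of finite words. We often identify a vertex $w \in X^\ast$ with the cylinder $wX^{\mathbb{N}}$.

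\medskip \noindent
The \emph{section} $g|_w$ of a tree automorphism $g$ is defined by $(w\xi)^g=w^g \xi^{g|_w}$. Sections are also defined in $F$, by the rules
$$(xy)|_w = x|_w \, y|_{w^x}, \qquad x|_{wv}=(x|_w)|_v, \qquad a_0|_{d-1}=a_{p-1}, \qquad a_i|_0=a_{i-1} \ (i \neq 0),$$
the other sections of the generators at the first level being trivial. The maps $x \mapsto x|_w$ are $1$-Lipschitz. If $e_i : F \to \mathbb{Z}$ denotes the exponent sum of $a_i$, then
\begin{equation}\label{eq:Exp}
e_i(x) = \sum_{w \in X^n} e_{i-n}(x|_w) \qquad \text{and} \qquad e_{p-1}(x|_y) = \left\lfloor \frac{y+e_0(x)}{d} \right\rfloor \quad (y \in X).
\end{equation}
As $N$ fixes every vertex, $\psi_w : \gamma \mapsto \gamma|_w$ is an endomorphism of $N$, and $(\gamma x)|_w = \psi_w(\gamma) \, x|_w$. Let $\sigma$ be the endomorphism of $F$ given by $\sigma(a_i)=a_{i+1}$ for $0 \leq i \leq p-2$ and $\sigma(a_{p-1})=a_0^d$. Then $\sigma(x)$ fixes the first level, and
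\begin{equation}\label{eq:Sigma}
\sigma(x)|_0 = x, \qquad \sigma(x)|_y = a_{p-1}^{e_{p-1}(x)} \quad (y \neq 0).
\end{equation}

\paragraph{Schreier graphs.} We number the positions in a word from $0$, and the \emph{type} of a position is its class modulo $p$. Let $Y_j^n \subset X^n$ be the set of the words whose non-zero letters all sit at positions of type $j$. Its cardinality $\ell_j(n)$ satisfies $\rho^n/d \leq \ell_j(n) \leq d \rho^n$. For $u \in Y_j^n$, let $\nu(u) \in \{0, \ldots, \ell_j(n)-1\}$ be the integer whose digits in base $d$, least significant first, are the letters of $u$ at the positions of type $j$. An induction on $n$ gives the following.
\begin{itemize}
	\item[(S1)] The generator $a_j$ preserves $Y_j^n$ and adds $1$ to $\nu$ modulo $\ell_j(n)$. Its section at $u \in Y_j^n$ is $a_{j-n}$ if $\nu(u)=\ell_j(n)-1$, and is trivial otherwise.
	\item[(S2)] If $u \in X^n \setminus Y_j^n$, write $u=u_1u_2$ with $u_1 \in Y_j^m$ and $m$ maximal. Then $u^{a_j}=u_1^{a_j}u_2$ and $a_j|_u=1$.
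\end{itemize}
Notice also that $\sigma^n(a_{j-n})=a_j^{\ell_j(n)}$. The union $Y^n$ of the $Y_j^n$ is a bouquet of $p$ cycles based at $0^n$. For $u \in X^n$, let $r(u) \in Y^n$ be obtained by replacing the shortest possible prefix of $u$ with zeros. In the situation of (S2), the first letter of $u_2$ is non-zero and sits at a position of type different from $j$. Hence $r(u)=r(0^mu_2)=r(u^{a_j})$.

\medskip \noindent
Let $T_n$ be the Cayley tree of $F$ in which the edges labelled $a_{j-n}$ have length $\ell_j(n)$. We say that these edges have \emph{type} $j$. Given $w \in X^n$, define $\pi_w : F \to T_n$ as follows: if $r(w^x) \in Y_j^n$, then $\pi_w(x)$ is the point of the edge $[x|_w, x|_w a_{j-n}]$ at distance $\nu(r(w^x))$ from $x|_w$. The distance from $\pi_w(x)$ to the nearest vertex of $T_n$ depends only on $u=w^x$, and we denote it by $\delta(u)$. It vanishes exactly when $u=0^n$.

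\begin{lemma}\label{lem:Tree}
Let $w \in X^n$.
\begin{itemize}
	\item[(i)] If $w^x \in Y_j^n$, multiplying $x$ on the right by $a_j^{\pm 1}$ moves $\pi_w(x)$ by $\pm 1$ along an edge of type $j$. Otherwise, it does not move $\pi_w(x)$.
	\item[(ii)] We have $\dist(x|_w,y|_w) \leq d \rho^{-n} \dist(x,y)+2$ for all $x,y \in F$. If $\gamma \in N$ satisfies $\dist(x,\gamma x)< \rho^n/d$ for some $x \in F$, then $\psi_w(\gamma)=1$.
	\item[(iii)] For every $u \in X^n$, there is $s \in F$ with $u^s=0^n$, $\|s\| \leq c \, \delta(u)$ and $\| s|_u \| \leq 1$.
	\item[(iv)] For all $x,z \in F$ and $u \in X^n$, there is $y \in F$ such that $w^y=u$, $y|_w=z$ and $\dist(x,y) \leq c \rho^n (1+ \dist(x|_w,z))$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) restates (S1) and (S2). So $\pi_w$ is $1$-Lipschitz. Item (ii) follows, because the edges of $T_n$ have length at least $\rho^n/d$, because $\pi_w(\gamma x)=\psi_w(\gamma)\pi_w(x)$, and because $F$ acts freely on $T_n$.

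\medskip \noindent
For (iii), we may assume that $u \neq 0^n$. If $u \notin Y^n$, let $j$ be the type of the position of its first non-zero letter, and write $u=u_1u_2$ as in (S2). The element $a_j^{-\nu(u_1)}$ has length at most $d\rho^m$ and sends $u$ to $0^mu_2$ with trivial section. By iterating, we reach $r(u)$. The successive values of $m$ increase, and they are at most the position $m_\ast$ of the first non-zero letter of $r(u)$. So the total length is at most $c \rho^{m_\ast}$. If $r(u) \in Y_i^n$, then $\delta(u)$ is a non-zero multiple of $\ell_i(m_\ast)$, so this length is at most $c\, \delta(u)$. Finally, we go from $r(u)$ to $0^n$ along $Y_i^n$ in $\delta(u)$ steps.

\medskip \noindent
For (iv), let $s$ and $s'$ be given by (iii) for $w^x$ and $u$ respectively. Take $y:=xs\, \sigma^n(z') \, s'^{-1}$, where $z':=((xs)|_w)^{-1} z \, s'|_u$.
\end{proof}

\paragraph{Level stabilisers.} Let $\St(n) \leq G$ be the pointwise stabiliser of $X^n$. It embeds into $G^{X^n}$ by taking sections.

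\begin{lemma}\label{lem:Algebra}
\begin{itemize}
	\item[(i)] The $e_i$ vanish on $N$, so they are defined on $G$. Moreover, $\sigma(N) \subset N$, and $\psi_w(N)=N$ for every $w \in X^\ast$.
	\item[(ii)] A family $(g_w) \in G^{X^n}$ belongs to $\St(n)$ if and only if, for every vertex $u$ with $|u|<n$, the sum of the $e_{|u|-n}(g_w)$ over the words $w$ starting with $uy$ does not depend on $y \in X$. In particular, $[G,G]^{X^n} \leq \St(n)$.
	\item[(iii)] The group $G$ is torsion-free and does not have polynomial growth. No non-trivial automorphism of $X^\ast$ centralises a finite-index subgroup of $G$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Tree}(ii), the sections of an element of $N$ at a deep level are trivial in $F$. So $e_i(N)=0$ by \eqref{eq:Exp}, and then $\sigma(N) \subset N$ by \eqref{eq:Sigma}. Since $\psi_{0^n} \circ \sigma^n$ is the identity of $N$ and $F$ is transitive on $X^n$, every $\psi_w$ is onto.

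\medskip \noindent
For $n=1$, the condition in (ii) says that the $e_{p-1}(g_y)$ are all equal. It is necessary by \eqref{eq:Exp}. It is sufficient because $\St(1)$ contains $a_0^d=(a_{p-1}, \ldots, a_{p-1})$, and contains $\ker(e_{p-1})$ in each coordinate by \eqref{eq:Sigma} and conjugation by powers of $a_0$. The general case follows by induction from \eqref{eq:Exp}.

\medskip \noindent
An element $g$ of finite order satisfies $e_0(g)=0$. So it fixes the first level, and its sections have finite order. By induction, $g=1$. As $a_1$ is supported on the cylinder $0$ and $a_0^{-1}a_1a_0$ on the cylinder $1$, the group $[G,G]$ is non-trivial. By (ii), every cylinder then supports an element of infinite order, so $G$ contains free abelian groups of every rank. Finally, an automorphism that moves a vertex does not commute with any non-trivial element supported on the corresponding cylinder.
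\end{proof}

\noindent
We record a consequence of \eqref{eq:Exp} and of the case $n=1$ of Lemma~\ref{lem:Algebra}(ii). Let $y_0 \in X$ and let $g,h \in G$ satisfy $|e_0(g)-e_0(h)| \leq 1$. By multiplying the sections of $h$ by small powers of $a_{p-1}$, we find $k \in G$ such that
\begin{equation}\label{eq:Mix}
k|_{y_0}=g|_{y_0} \qquad \text{and} \qquad \dist(k|_y,h|_y) \leq 2 \ \text{ for all } y \in X \setminus \{y_0\}.
\end{equation}

\paragraph{Truncations.} Set $N_n := \bigcap_{w \in X^n} \ker (\psi_w)$. The next lemma says that $N_n$ is killed in the truncation of $G$ at scale $\rho^n$.

\begin{lemma}\label{lem:Truncation}
The group $N_n$ lies in the normal closure in $F$ of the elements of $N$ of length at most $c \rho^n$.
\end{lemma}

\begin{proof}
First, we show that $N_1$ lies in the normal closure of a finite set $\mathcal{R} \subset N$. The stabiliser of the first level in $F$ is free on $t:=a_0^d$ and the $b_{i,y}:=a_0^{-y}a_ia_0^y$, where $1 \leq i \leq p-1$ and $y \in X$. So it decomposes as $(\ast_{y \in X} M_y) \rtimes \langle t \rangle$, where $M_y$ is generated by the conjugates of the $b_{i,y}$ under $\langle t \rangle$. Taking sections sends $t$ to $(a_{p-1}, \ldots, a_{p-1})$, and sends $M_y$ isomorphically onto the copy of $\ker(e_{p-1}) \leq F$ in the coordinate $y$. Consequently, $N_1$ is the normal closure of the $[M_y,M_{y'}]$ with $y \neq y'$.

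\medskip \noindent
For $0 \leq i<k \leq p-1$, the elements $a_k$ and $a_i^{-1}a_ka_i$ commute in $G$. Indeed, they have disjoint supports if $i=0$, and otherwise taking sections at $0$ reduces us to the pair $(i-1,k-1)$. So $a_{p-1}$ commutes with $[a_{i},a_{p-1}]$ in $G$, which implies that $[t,[b_{i,y},t]] \in N$. Modulo these relations, $M_y$ is generated by the finitely many elements $b_{i,y}$ and $t^{-1}b_{i,y}t$. We take for $\mathcal{R}$ these relations, together with the commutators between the generators just listed for distinct values of $y$.

\medskip \noindent
Now let $\gamma \in N_{n+1}$. Its sections $\gamma|_y$ belong to $N_n$, and \eqref{eq:Sigma} shows that $\gamma$ has the same sections at the first level as $\prod_{y} a_0^{-y} \sigma(\gamma|_y) a_0^y$. Thus $N_{n+1}$ lies in the normal closure of $N_1 \cup \sigma(N_n)$. By induction, $N_n$ lies in the normal closure of $\bigcup_{k<n} \sigma^k(\mathcal{R})$. We conclude since $\| \sigma^k(x) \| \leq d \rho^k \|x\|$.
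\end{proof}

\section{Quasi-isometries act on the rooted tree}\label{section:Tree}

\noindent
Let $G=B(d,p)$ and $G'=B(d',p')$. Primes indicate objects attached to $G'$. Given an integer $K \geq 1$, a \emph{$K$-equivalence} is a $K$-Lipschitz map $\varphi : G \to G'$ for which there is a $K$-Lipschitz map $\chi : G' \to G$ such that $\chi \varphi$ and $\varphi \chi$ are at distance at most $K$ from the identity. Every quasi-isometry is a $K$-equivalence for some $K$. We fix such a pair $(\varphi,\chi)$, and $C$ denotes constants depending only on $K$, $G$ and $G'$.

\medskip \noindent
Sending edges to geodesics extends $\varphi$ to a continuous map between Cayley graphs. Lifting it to the universal covers gives a $K$-Lipschitz map $\tp : F \to F'$ and a morphism $\varphi_\ast : N \to N'$ such that $\tp(\gamma x)=\varphi_\ast(\gamma) \tp(x)$. We define $\widetilde{\chi}$ and $\chi_\ast$ similarly.

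\begin{prop}\label{prop:Factor}
There is a constant $C_0$, depending only on $K$, $G$ and $G'$, such that the following holds whenever $\rho'^{\,n'} \geq C_0 \rho^n$. For every $u \in X'^{\,n'}$, there exists $w \in X^n$ such that
$$\dist \left( \varphi(g)|_u, \varphi(h)|_u \right) \leq C \left( 1+ \dist (g|_w,h|_w) \right) \quad \text{for all } g,h \in G.$$
\end{prop}

\begin{proof}
Consider the morphism $\alpha := \psi_u \circ \varphi_\ast : N \to N'$.

\begin{claim}\label{claim:Loops}
For every $x \in F$, there exist $\gamma_1, \gamma_2 \in N$ such that $\dist(x, \gamma_i x) \leq C \rho'^{\,n'}$ and such that $\alpha(\gamma_1)$ and $\alpha(\gamma_2)$ do not commute.
\end{claim}

\noindent
For $y \in F'$, write $\tp \widetilde{\chi}(y)= \beta_y y^\ast$, where $\beta_y \in N'$, where $\dist(y,y^\ast) \leq K$, and where $y^{-1}y^\ast$ depends only on the image of $y$ in $G'$. If $y$ and $z$ are adjacent, then $\beta_y^{-1}\beta_z$ moves $z^\ast$ by at most $K^2+2K+1$. So, if $C_0$ is large enough, Lemma~\ref{lem:Tree}(ii) shows that $\psi_u(\beta_y)$ does not depend on $y$. Since $\beta_{\beta y}= \varphi_\ast \chi_\ast(\beta) \beta_y \beta^{-1}$ for every $\beta \in N'$, the morphism $\alpha \circ \chi_\ast$ is conjugate to $\psi_u$.

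\medskip \noindent
The group $N'$ is a non-trivial normal subgroup of $F'$, so we can fix two non-commuting elements $r_1,r_2 \in N'$. By Lemma~\ref{lem:Tree}(iii), there is $y \in F'$ at distance at most $C \rho'^{\,n'}$ from $\tp(x)$ such that $u^y=0^{n'}$. The elements $\beta_i := y \sigma'^{\,n'}(r_i) y^{-1}$ of $N'$ move $\tp(x)$ by at most $C \rho'^{\,n'}$, and their images under $\psi_u$ do not commute. Choose $\gamma \in N$ such that $\gamma \widetilde{\chi} \tp (x)$ is at distance at most $K$ from $x$. The elements $\gamma_i := \gamma \chi_\ast(\beta_i) \gamma^{-1}$ prove Claim~\ref{claim:Loops}.

\begin{claim}\label{claim:Prime}
There exists $w \in X^n$ such that $\ker(\psi_w) \subset \ker(\alpha)$.
\end{claim}

\noindent
By Lemma~\ref{lem:Truncation}, every element of $N_n$ is a product of elements of $N$ each of which moves some point of $F$ by at most $c \rho^n$. Their images under $\varphi_\ast$ move some point of $F'$ by at most $Kc\rho^n$. So, if $C_0$ is large enough, Lemma~\ref{lem:Tree}(ii) gives $\alpha(N_n)=1$. By Claim~\ref{claim:Loops}, $\alpha(N)$ is a non-abelian free group, and in such a group the commutator of two non-trivial normal subgroups is non-trivial. If the normal subgroups $\alpha(\ker \psi_w)$, $w \in X^n$, were all non-trivial, then so would be their iterated commutator. But this commutator lies in $\alpha(N_n)$. Claim~\ref{claim:Prime} is proved.

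\medskip \noindent
Now let $x,y \in F$ satisfy $w^x=w^y$ and $x|_w=y|_w$, so that $s:=yx^{-1}$ fixes $w$ with trivial section. Let $\gamma_1,\gamma_2$ be given by Claim~\ref{claim:Loops} for $x$. The element $s \gamma_i s^{-1}$ moves $y$ as much as $\gamma_i$ moves $x$. It has the same image as $\gamma_i$ under $\psi_w$, hence under $\alpha$. By Lemma~\ref{lem:Tree}(ii), the elements $\alpha(\gamma_1)$ and $\alpha(\gamma_2)$ therefore move both $\tp(x)|_u$ and $\tp(y)|_u$ by at most some constant $D=D(K,G,G')$ in the Cayley tree of $F'$. So their axes share a segment of length at least $\dist(\tp(x)|_u,\tp(y)|_u)-D$. In a free group, the axes of two non-commuting elements cannot share a segment longer than the sum of their translation lengths. Hence $\dist(\tp(x)|_u,\tp(y)|_u) \leq 3D$.

\medskip \noindent
For arbitrary $x,y \in F$, Lemma~\ref{lem:Tree}(iv) provides $y_1$ such that $w^{y_1}=w^y$, $y_1|_w=y|_w$ and $\dist(x,y_1) \leq c\rho^n(1+\dist(x|_w,y|_w))$. Applying Lemma~\ref{lem:Tree}(ii) to $\tp(x),\tp(y_1)$ and the previous paragraph to $y_1,y$ gives the desired inequality in $F$. It descends to $G$: since $\psi_w(N)=N$, any $g,h \in G$ have lifts $x,y$ such that $\dist(x|_w,y|_w)=\dist(g|_w,h|_w)$.
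\end{proof}

\paragraph{The boundary map.} We say that $w \in X^\ast$ \emph{controls} $u \in X'^{\,\ast}$ (for $\varphi$) if $\dist(\varphi(g)|_u,\varphi(h)|_u)$ is bounded by a function of $\dist(g|_w,h|_w)$. In this case, every ancestor of $w$ controls every descendant of $u$. Notice that only finitely many elements of $G'$ have prescribed sections at a given level. So $w$ controls $u$ as soon as it controls all the descendants of $u$ at some level.

\begin{lemma}\label{lem:Unique}
Two distinct vertices $w_1,w_2 \in X^n$ cannot control the same vertex $u$.
\end{lemma}

\begin{proof}
Assume that they do. The subgroup $H:=[G,G]^{X^n}$ is normal in $G$, and $G/H$ is virtually abelian. Every $h \in H$ is a product $h_1h_2$ of elements of $H$ with $h_1|_{w_1}=h_2|_{w_2}=1$. So the map $g \mapsto \varphi(g)|_u$ sends the cosets of $H$ to uniformly bounded sets. Therefore the image of the ball of radius $R$ has cardinality at most polynomial in $R$. By Lemma~\ref{lem:Tree}(iv), a bounded neighbourhood of this image contains a ball of radius linear in $R$. Thus $G'$ has polynomial growth, contradicting Lemma~\ref{lem:Algebra}.
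\end{proof}

\noindent
Let $\xi' \in X'^{\,\mathbb{N}}$. By Proposition~\ref{prop:Factor} and Lemma~\ref{lem:Unique}, each level of $X^\ast$ contains exactly one vertex that controls some prefix of $\xi'$. These vertices are the prefixes of a point of $X^{\mathbb{N}}$, which depends continuously on $\xi'$. The same construction for $\chi$ gives a continuous map $f : X^{\mathbb{N}} \to X'^{\,\mathbb{N}}$. Control is transitive under composition and is not affected by bounded perturbations. So Lemma~\ref{lem:Unique}, applied to the identity, shows that our two maps are inverse to each other. We call the homeomorphism $f$ the \emph{boundary map} of $\varphi$.

\medskip \noindent
Given a clopen set $U \subset X^{\mathbb{N}}$, write it as a union of cylinders $w$ of the same level, and let $\dist_U(g,h)$ be the largest of the corresponding $\dist(g|_w,h|_w)$. The pseudo-metrics obtained from different levels bound each other. By construction of $f$,
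\begin{equation}\label{eq:Clopen}
\dist_U(g,h) \ \text{ and } \ \dist_{f(U)}(\varphi(g),\varphi(h)) \ \text{ are bounded by functions of each other.}
\end{equation}

\begin{prop}\label{prop:TreeIso}
We have $d=d'$, and $f$ is induced by an isomorphism of rooted trees.
\end{prop}

\begin{proof}
Let $y_0 \in X'$ and $U:=f^{-1}(y_0X'^{\,\mathbb{N}})$. We claim that $U$ is a union of cylinders of the first level. Assume that it is not, and fix $n \geq 2$ such that $U$ is a union of cylinders of level $n$. We think of $U$ and of its complement $U^c$ as subsets of $X^n$.

\medskip \noindent
For $j \in \mathbb{Z}/p\mathbb{Z}$, let $V_j \leq \mathbb{R}^{X^n}$ be the space of the vectors $v$ such that, for every vertex $u$ with $|u|<n$ and $|u| \equiv j$, the sum of the coordinates of $v$ below $uy$ does not depend on $y \in X$. For $g \in \St(n)$, set $v_j(g):=(e_{j-n}(g|_w))_{w \in X^n}$. By Lemma~\ref{lem:Algebra}(ii), the morphism $g \mapsto (v_j(g))_j$ maps $\St(n)$ onto the integer points of $\bigoplus_j V_j$.

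\medskip \noindent
Consider a subtree of depth $n$ that contains the root, all the children of its vertices of level $\equiv j$, and exactly one child of each of its other vertices. We call its set of leaves a \emph{$j$-circuit}. The indicator function of a $j$-circuit belongs to $V_j$. Conversely, a vector of $V_j$ supported on a $j$-circuit is constant on it, as one sees by descending from the root.

\medskip \noindent
Let $j \in \{0,1\}$. Some cylinder of level $j$ meets both $U$ and $U^c$. As a complete multipartite graph is connected, we can find $w_1 \in U$ and $w_2 \in U^c$ whose longest common prefix has length exactly $j$. They lie on a common $j$-circuit. Its indicator function is not the sum of two vectors of $V_j$ supported on $U$ and on $U^c$ respectively. So there is a linear form $\lambda_j$ on $V_j$ that takes the value $1$ on this indicator function and vanishes on all the vectors supported on $U$ or on $U^c$. Such a form can be computed from the coordinates in $U$ alone, and also from the coordinates in $U^c$ alone. Consequently, the morphism
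$$\Lambda : \St(n) \to \mathbb{R}^2, \qquad g \mapsto \big( \lambda_0(v_0(g)), \lambda_1(v_1(g)) \big)$$
is Lipschitz for $\dist_U$ and for $\dist_{U^c}$, and its image contains $\mathbb{Z}^2$.

\medskip \noindent
After a bounded perturbation, $\chi$ takes its values in $\St(n)$. If $g,h \in G'$ satisfy $e_0(g)=e_0(h)$, then \eqref{eq:Mix} and \eqref{eq:Clopen} show that $\Lambda \chi(g)-\Lambda \chi(h)$ is bounded independently of $g$ and $h$. So the image under $\Lambda \chi$ of the ball of radius $R$ in $G'$ is covered by $2R+1$ discs of bounded radius. But $\chi$ is a quasi-isometry and $\Lambda$ is a morphism whose image contains $\mathbb{Z}^2$, so a bounded neighbourhood of this image contains a disc of radius linear in $R$. This contradiction proves our claim.

\medskip \noindent
By symmetry, $f$ induces a bijection $y \mapsto y'$ between the first levels, and $d=d'$. By \eqref{eq:Clopen}, the rule $g|_y \mapsto \varphi(g)|_{y'}$ defines, up to bounded error, a coarse equivalence $G \to G'$, hence a quasi-isometry. Its boundary map is the restriction of $f$ to the cylinder $y$. We conclude by induction on the level.
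\end{proof}

\noindent
From now on, $f$ also denotes this isomorphism of trees. Every vertex $w$ controls $f(w)$.

\begin{lemma}\label{lem:Height}
Let $w \in X^\ast$. If $|e_0(g|_w)-e_0(h|_w)| \leq 1$, then $|e_0(\varphi(g)|_{f(w)})-e_0(\varphi(h)|_{f(w)})|$ is bounded. The bound depends only on $d$ and on the functions with which $w0$ and $w1$ control $f(w0)$ and $f(w1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Mix} and Lemma~\ref{lem:Tree}(iv), there is $k \in G$ such that $k|_{w0}=g|_{w0}$ and $\dist(k|_{w1},h|_{w1}) \leq 2$. So $\varphi(k)$ has a section close to that of $\varphi(g)$ at $f(w0)$, and a section close to that of $\varphi(h)$ at $f(w1)$. By \eqref{eq:Exp}, any one section of an element at the first level determines its image under $e_0$ up to an error of $d$.
\end{proof}

\begin{cor}\label{cor:Same}
We have $p=p'$, so $G=G'$. Moreover, there is a function $\Theta$, depending only on $K$ and $G$, such that
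$$\dist \left( \varphi(g)|_{f(w)}, \varphi(h)|_{f(w)} \right) \leq \Theta \left( \dist(g|_w,h|_w) \right) \quad \text{for all } g,h \in G \text{ and } w \in X^\ast.$$
\end{cor}

\begin{proof}
In $G$, we have $e_0(g)= \sum_{|w|=p} e_0(g|_w)$. By Lemma~\ref{lem:Height}, applied to $\chi$ and to $\varphi$, the function $e_0$ is therefore bounded on every subset of $G'$ on which the functions $h \mapsto e_0(h|_u)$, $|u|=p$, are bounded. The sections at level $p$ of the elements of $\langle a_0 \rangle \leq G'$ are powers of $a_{-p}$, where the index is read modulo $p'$. Hence $p'$ divides $p$, and $p=p'$ by symmetry.

\medskip \noindent
Fix $m$ such that $\rho^m \geq C_0$. By Proposition~\ref{prop:Factor} and Lemma~\ref{lem:Unique}, every vertex $w$ controls all the descendants of $f(w)$ at depth $m$, with the same constant $C$. As $m$ does not depend on $w$, the second assertion follows.
\end{proof}

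\section{Winding numbers}\label{section:Winding}

\noindent
Let $w \in X^m$ and $j \in \{0, \ldots, p-1\}$. Along a path in the Cayley graph of $F$, we say that a step from $x$ to $xa_j^{\pm 1}$ is \emph{counted by $w$} if $w^x \in Y_j^m$. The \emph{winding number} $W_w^j(x)$ is the signed number of steps labelled $a_j^{\pm 1}$ that are counted by $w$ along a path from $1$ to $x$. By Lemma~\ref{lem:Tree}(i), it is the signed length travelled by $\pi_w$ along the edges of type $j$ of $T_m$. In particular,
\begin{equation}\label{eq:Winding}
\left| W_w^j(x) - \ell_j(m) \, e_{j-m}(x|_w) \right| \leq \ell_j(m).
\end{equation}

\paragraph{Quasi-isometries are affine.} The \emph{oscillation} of a real function is the diameter of its image.

\begin{prop}\label{prop:Affine}
There is $E=E(K,G) \geq 1$ such that the following holds for every $K$-equivalence $\varphi : G \to G$. There exist real numbers $\kappa_v$, indexed by the vertices $v$ with $|v|<p$ and satisfying $1/E \leq |\kappa_v| \leq E$, such that, whenever $v$ is a prefix of $w$ and $j=|v|$, the function
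$$x \mapsto W^j_{f(w)}(\tp(x)) - \kappa_v W_w^j(x)$$
has oscillation at most $E \rho^{|w|}$ on $F$.
\end{prop}

\begin{proof}
In this proof, the bounds $O(1)$ depend only on $K$ and $G$. By Lemma~\ref{lem:Height} and Corollary~\ref{cor:Same}, for every vertex $w$ there is a $C$-Lipschitz function $h_w : \mathbb{Z} \to \mathbb{Z}$ such that
$$e_0(\varphi(g)|_{f(w)}) = h_w(e_0(g|_w)) + O(1) \quad \text{for every } g \in G.$$
Fix $y \in X$. By \eqref{eq:Exp}, every $z \in G$ satisfies
$$e_0(z) = d \sum_{u \in X^{p-1}} e_0(z|_{yu}) + O(1).$$
We apply this to $z=g|_w$, and also to $z=\varphi(g)|_{f(w)}$ with the last letter of $f(wy)$ in place of $y$. The integers $t_u:=e_0(g|_{wyu})$ can be prescribed arbitrarily, since $g|_{wy}$ can be any element of $G$ and since $(a_0^{t_u})_u$ belongs to $\St(p-1)$ by Lemma~\ref{lem:Algebra}(ii). Hence
$$h_w \Big( d \sum_{u} t_u \Big) = d \sum_{u} h_{wyu}(t_u) + O(1) \quad \text{for every } (t_u) \in \mathbb{Z}^{X^{p-1}}.$$
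There are at least two indices $u$. By setting all the $t_u$ but one or two equal to zero, we see that $t \mapsto h_w(dt)-h_w(0)$ is a quasimorphism of $\mathbb{Z}$ with defect $O(1)$. So there is $\kappa_w \in \mathbb{R}$ such that $h_w(t)=h_w(0)+ \kappa_w t + O(1)$, and the same equation shows that $\kappa_{wyu}=\kappa_w$. Thus $\kappa_w=\kappa_v$, where $v$ is the prefix of $w$ such that $|v|<p$ and $|v| \equiv |w|$ modulo $p$. We have $|\kappa_w| \leq C$. The slope obtained for $\chi$ at $f(w)$ is $1/\kappa_w$, so we also have $|\kappa_w| \geq 1/C$.

\medskip \noindent
Finally, let $v$ be a prefix of $w$ with $j=|v|<p$. Let $k<p$ be the non-negative integer congruent to $j-|w|$. By \eqref{eq:Exp}, $e_{j-|w|}(g|_w)$ is the sum of the $e_0(g|_{wu})$ over $u \in X^k$, and all the slopes $\kappa_{wu}$ are equal to $\kappa_v$. We conclude with \eqref{eq:Winding}.
\end{proof}

\paragraph{The cost of not winding.} Proposition~\ref{prop:Affine} determines $\pi_{f(w)} \circ \tp$ only up to errors comparable to the edges of the tree. The next lemma gains a logarithm by using all the scales at once.

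\begin{lemma}\label{lem:Log}
Let $x_0, \ldots, x_L$ be a path in the Cayley graph of $F$. Let $w \in X^n$, $j \in \{0, \ldots, p-1\}$, $\varepsilon \in \{\pm 1\}$ and $E \geq 1$, and let $k$ be an integer such that $d^k \geq 2dE$. Assume that
$$\varepsilon \left( W_v^j(x_t)-W_v^j(x_s) \right) \leq E \rho^{|v|}$$
for all $s \leq t$ and all the prefixes $v$ of $w$ with $|v| \equiv j$ modulo $p$. If $t \mapsto \pi_w(x_t)$ crosses, in the direction $\varepsilon$, a segment of length $R \geq 4$ contained in an edge of type $j$, then
$$L \geq \frac{R}{4} \left\lfloor \frac{\log_d (R/4)}{k} \right\rfloor.$$
\end{lemma}

\begin{proof}
Let $i \geq 0$ be an integer such that $\ell := d^{(i+1)k} \leq R/4$. Set $m:=j+ikp$ and $m':=m+kp$, so that $\ell_j(m)=d^{ik}$ and $\ell_j(m')=\ell$. We have $m'<n$ because $R \leq \ell_j(n)$. Let $v$ and $v'$ be the prefixes of $w$ of lengths $m$ and $m'$. We only consider steps labelled $a_j^{\pm 1}$. A step counted by $w$ is counted by $v'$, and a step counted by $v'$ is counted by $v$.

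\begin{claim}\label{claim:Steps}
At least $R/4$ steps of the path are counted by $v$ but not by $v'$.
\end{claim}

\noindent
Mark the points of our edge whose distance to its initial vertex is a multiple of $\ell$. The crossed segment contains at least $R/\ell-2 \geq R/(2\ell)$ intervals bounded by consecutive marks. For each of them, let $t$ be the first time during the crossing at which the far end of the interval is reached, and $s$ the last time before $t$ at which the path sits at its near end. The periods $[s,t]$ have pairwise disjoint interiors.

\medskip \noindent
Let $s<s'<t$ and $u:=w^{x_{s'}}$. Since $\pi_w(x_{s'})$ lies strictly between two marks, $r(u)$ belongs to $Y_j^n$ and $\nu(r(u))$ is not a multiple of $\ell$. So $r(u)$ has a non-zero letter at a position smaller than $m'$, which implies that $u$ and $r(u)$ agree from the position $m'$ on. Therefore, if the step starting at time $s'$ is counted by $v'$, then it is counted by $w$. The step starting at time $s$ moves $\pi_w$, so it is counted by $w$ as well. Hence
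$$\varepsilon \left( W_{v'}^j(x_t)-W_{v'}^j(x_s) \right) = \varepsilon \left( W_{w}^j(x_t)-W_{w}^j(x_s) \right) = \ell.$$
On the other hand, $\varepsilon ( W_{v}^j(x_t)-W_{v}^j(x_s)) \leq E \rho^m \leq dE \, \ell_j(m) \leq \ell/2$. So at least $\ell/2$ steps of the period $[s,t]$ are counted by $v$ but not by $v'$. Summing over the intervals proves Claim~\ref{claim:Steps}.

\medskip \noindent
The sets of steps given by the claim for distinct values of $i$ are disjoint, and there are $\lfloor \log_d(R/4)/k \rfloor$ admissible values of $i$.
\end{proof}

\section{Proof of the main theorem}\label{section:Proof}

\noindent
A \emph{sign change} is an automorphism of $G$ that sends each $a_i$ to $a_i^{\pm 1}$. Sign changes form a finite group of isometries of $G$. All our results will be deduced from the following statement.

\begin{prop}\label{prop:Standard}
For every $K$, there exist $n \geq p$ and $C \geq 0$ such that the following holds. For every $K$-equivalence $\varphi : G \to G$, with boundary map $f$, and for every $w \in X^n$, there exist $q_w \in G$ and a sign change $\tau_w$ such that
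$$\dist \left( \varphi(g)|_{f(w)}, \, q_w \tau_w(g|_w) \right) \leq C \quad \text{for every } g \in G.$$
If all the numbers $\kappa_v$ from Proposition~\ref{prop:Affine} are positive, then every $\tau_w$ is trivial.
\end{prop}

\begin{proof}
Let $E$ be given by Proposition~\ref{prop:Affine} and set $M:=\max(d,2E^2)$. Let $A=A(K,G)$ be a large constant, to be determined by the inequalities below. Set $R:= \lfloor \rho^n/(dA) \rfloor$, so that the edges of $T_n$ have length at least $AR$. The level $n$ will be chosen large in terms of $K$ and $G$.

\medskip \noindent
Fix $w \in X^n$ and set $w':=f(w)$. For $0 \leq j<p$, let $\kappa_j$ be the number attached to the prefix of $w$ of length $j$, and $\varepsilon_j$ its sign. We say that $x \in F$ is \emph{central} if $w^x=0^n$. Given a central element $x$ and an index $j$, join the successive points
$$\tp(xa_j^t), \qquad 0 \leq t \leq \lceil M \rho^n \rceil,$$
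by geodesics. This yields a path $P(x,j)$ in $F$ of length at most $K \lceil M \rho^n \rceil$. We call its image under $\pi_{w'}$ the \emph{shadow} of $P(x,j)$.

\begin{claim}\label{claim:Cross}
If $n$ is large enough, the shadow of $P(x,j)$ crosses no segment of length $R$ in an edge of type $i \neq j$. Nor does it cross a segment of length $R$ in an edge of type $j$ in the direction $-\varepsilon_j$.
\end{claim}

\noindent
For every prefix $v$ of $w$, the difference $W_v^i(xa_j^t)-W_v^i(x)$ is equal to $t$ if $i=j$, and to $0$ otherwise. By Proposition~\ref{prop:Affine}, the path $P(x,j)$ therefore satisfies the assumption of Lemma~\ref{lem:Log} for the vertex $w'$, with $E+2K$ in place of $E$, for each of the types and directions listed in the claim. A crossing would force the length of $P(x,j)$ to be at least a constant times $R \log R$. This exceeds $K \lceil M \rho^n \rceil$ when $n$ is large, proving Claim~\ref{claim:Cross}. We fix such an $n$, which depends only on $K$ and $G$.

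\begin{claim}\label{claim:Vertex}
If $x$ is central, then $\pi_{w'}(\tp(x))$ lies at distance less than $R$ from a vertex of $T_n$.
\end{claim}

\noindent
Otherwise, this point lies in an edge of some type $i$, at distance at least $R$ from both endpoints. Choose $j \neq i$. By Claim~\ref{claim:Cross}, the shadow of $P(x,j)$ never leaves this edge, so $W_{w'}^j$ is constant along $P(x,j)$. But Proposition~\ref{prop:Affine} shows that it varies by at least $|\kappa_j| M \rho^n - E \rho^n>0$. Claim~\ref{claim:Vertex} is proved. We denote the vertex it provides by $J(x) \in F$.

\medskip \noindent
Claim~\ref{claim:Vertex} also applies to $\chi$, whose boundary map is $f^{-1}$. Given $g \in G$, Lemma~\ref{lem:Tree}(iii) provides an element $h$ such that $w'^{\,h}=0^n$ and $\dist(h,\varphi(g)) \leq c \, \delta(w'^{\,\varphi(g)})$. Then $\delta(w^{\chi(h)})<R$. As $g \mapsto \delta(w^g)$ is $1$-Lipschitz, we get
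\begin{equation}\label{eq:Delta}
\delta(w^g) \leq R+K+cK \, \delta \big( w'^{\,\varphi(g)} \big) \quad \text{for every } g \in G.
\end{equation}

\begin{claim}\label{claim:Edge}
Let $x$ be central, let $0 \leq j<p$, and set $\ell:=\ell_j(n)$. Then $J(xa_j^{\ell}) = J(x) a_{j-n}^{\varepsilon_j}$.
\end{claim}

\noindent
The element $xa_j^\ell$ is central, and $\ell \leq M\rho^n$. Let $P$ be the part of $P(x,j)$ corresponding to $0 \leq t \leq \ell$. Its shadow starts at distance less than $R$ from $J(x)$ and ends at distance less than $R$ from $J(xa_j^\ell)$. As $A \geq 3$, it crosses a segment of length $R$ in every edge of the geodesic between these two vertices. By Claim~\ref{claim:Cross}, it follows that $J(xa_j^{\ell}) = J(x) a_{j-n}^{\varepsilon_j k}$ for some $k \geq 0$. Notice that $\delta(w^{xa_j^t})= \min(t,\ell-t)$ for $0 \leq t \leq \ell$.

\medskip \noindent
Assume that $k=0$. If the shadow of $P$ reached distance $2R$ from $J(x)$, it would cross a segment of length $R$ in both directions, which Claim~\ref{claim:Cross} forbids. So it stays within $2R$ of $J(x)$. Applying \eqref{eq:Delta} to $xa_j^{\lfloor \ell/2 \rfloor}$ yields $\lfloor \ell/2 \rfloor \leq R+K+2cKR$. Since $\ell \geq AR$, this is false if $A$ is large enough.

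\medskip \noindent
Assume that $k \geq 2$. Then the shadow of $P$ passes through the vertex $J':=J(x)a_{j-n}^{\varepsilon_j}$. So $\pi_{w'}(\tp(xa_j^t))$ is at distance at most $K$ from $J'$ for some $0 \leq t \leq \ell$. By \eqref{eq:Delta}, we have $\min(t,\ell-t) \leq R+K+cK^2$. Thus $J'$ lies at distance at most $K+K(R+K+cK^2)+R$ from $J(x)$ or from $J(xa_j^\ell)$. But $J'$ is distinct from these two vertices, so both distances are at least $AR$. This is again false if $A$ is large enough. Claim~\ref{claim:Edge} is proved.

\medskip \noindent
Let $\tau$ be the automorphism of $F$ sending each $a_{j-n}$ to $a_{j-n}^{\varepsilon_j}$, and fix a central element $x$. Recall that $\sigma^n(a_{j-n})=a_j^{\ell_j(n)}$. By Claim~\ref{claim:Edge}, we have $J(x \sigma^n(y))=J(x)\tau(y)$ for every $y \in F$. Hence
\begin{equation}\label{eq:Final}
\dist \left( \tp(x \sigma^n(y))|_{w'}, \, J(x) \tau(y) \right) \leq 1, \qquad \text{while} \quad (x\sigma^n(y))|_w = x|_w \, y.
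\end{equation}
If $y \in N$, then $x \sigma^n(y)$ and $x$ have the same image in $G$. So the image of $\tau(N)$ in $G$ is a finite subgroup, which is trivial because $G$ is torsion-free. Since $\tau^2=1$, it follows that $\tau$ induces a sign change $\tau_w$ of $G$. Let $q_w$ be the image in $G$ of $J(x) \tau(x|_w)^{-1}$. Every $g \in G$ has the same section at $w$ as the image of some $x \sigma^n(y)$. So \eqref{eq:Final} and Corollary~\ref{cor:Same} give the desired inequality with $C=\Theta(0)+1$.
\end{proof}

\noindent
Given a level $n$, equip $\Pi := G^{X^n}$ with the $\ell^1$-metric, and let $\iota : G \to \Pi$ be the map $g \mapsto (g|_w)_w$. It restricts to an injective morphism on $\St(n)$. It is Lipschitz, and $\dist(g,h)$ is bounded in terms of $\dist(\iota(g),\iota(h))$, because the sections of $g^{-1}h$ at level $n$ are the $(g|_w)^{-1}h|_w$. We will use the fact that two subgroups $H_1,H_2 \leq \Pi$ at finite Hausdorff distance are commensurable. Indeed, $H_1$ is then covered by finitely many cosets of $H_2$, each of which meets $H_1$ in at most one coset of $H_1 \cap H_2$, and conversely.

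\begin{proof}[Proof of Theorem~\ref{thm:Main}.]
We know from Proposition~\ref{prop:TreeIso} and Corollary~\ref{cor:Same} that $(d,p)=(d',p')$. Apply Proposition~\ref{prop:Standard}, and define an automorphism $\theta$ of $\Pi$ by
\begin{equation}\label{eq:Theta}
\theta(z)_{f(w)} := q_w \tau_w(z_w) q_w^{-1} \qquad (w \in X^n).
\end{equation}
Then $\iota \circ \varphi$ is at finite distance from $\theta \circ \iota$. As $\varphi$ is coarsely surjective, the subgroups $\iota(\St(n))$ and $\theta \iota(\St(n))$ are at finite Hausdorff distance, hence commensurable. Therefore $\iota^{-1} \theta \iota$ defines an isomorphism between two finite-index subgroups of $\St(n)$, and this isomorphism lies at finite distance from $\varphi$.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem~\ref{thm:Groups}.]
The condition is clearly sufficient. Conversely, assume that $\Gamma$ is quasi-isometric to $G=B(d,p)$. Conjugating the left translations of $\Gamma$ by a quasi-isometry yields maps $\varphi_\gamma : G \to G$, $\gamma \in \Gamma$, which are $K$-equivalences for a common $K$. Moreover, $\varphi_{\gamma \gamma'}$ is at finite distance from $\varphi_\gamma \varphi_{\gamma'}$, and $\gamma \mapsto \varphi_\gamma(1)$ is a quasi-isometry $\Gamma \to G$.

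\medskip \noindent
Let $n$ be the level given by Proposition~\ref{prop:Standard}. Let $\mathcal{I}$ be the group of isometries of $\Pi$ generated by the left translations, the permutations of the coordinates, and the sign changes in each coordinate. It contains $\Pi$ with finite index. By Proposition~\ref{prop:Standard}, for every $\gamma \in \Gamma$ there is $I_\gamma \in \mathcal{I}$ such that $\iota \circ \varphi_\gamma$ and $I_\gamma \circ \iota$ are at distance bounded independently of $\gamma$.

\medskip \noindent
An element $I \in \mathcal{I}$ that has bounded displacement on $\iota(G)$ is trivial. Indeed, $\iota(G)$ contains $[G,G]^{X^n}$, so $I$ does not permute the coordinates. On each coordinate, it is then a map $z \mapsto q\tau(z)$ with bounded displacement on all of $G$. Considering the $e_i$ shows that $\tau$ is trivial. So $q$ has a finite conjugacy class, and $q=1$ by Lemma~\ref{lem:Algebra}(iii).

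\medskip \noindent
It follows that $\gamma \mapsto I_\gamma$ is a morphism $\Gamma \to \mathcal{I}$. Its kernel $Q$ is finite, because $\gamma \mapsto I_\gamma(1)$ is at finite distance from the proper map $\gamma \mapsto \iota \varphi_\gamma(1)$. The preimage $\Gamma_0$ of $\Pi$ has finite index in $\Gamma$, so the points $\varphi_\gamma(1)$, $\gamma \in \Gamma_0$, are coarsely dense in $G$. Hence the subgroup $\Gamma_0/Q \leq \Pi$ is at finite Hausdorff distance from $\iota(\St(n))$, and these two subgroups are commensurable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:QI}.]
The morphism $\mathrm{Comm}(G) \to \mathrm{QI}(G)$ is onto by Theorem~\ref{thm:Main}. If a commensuration $\theta$ is at finite distance from the identity, then $g \mapsto g^{-1}\theta(g)$ takes finitely many values. The fibres of this map are the cosets of the subgroup fixed by $\theta$, which therefore has finite index. So our morphism is injective.

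\medskip \noindent
The conditions in Lemma~\ref{lem:Algebra}(ii) only involve exponent sums, and they are invariant under the automorphisms of the tree. So every tree automorphism whose sections at level $n$ belong to $G$ normalises $\St(n)$. This yields a morphism $\mathcal{A} \to \mathrm{Comm}(G)$, which is injective by Lemma~\ref{lem:Algebra}(iii).

\medskip \noindent
The slopes $\kappa_v$ of Proposition~\ref{prop:Affine} depend only on the class of $\varphi$ in $\mathrm{QI}(G)$. They satisfy $\kappa_v(\varphi' \circ \varphi)= \kappa_{f(v)}(\varphi') \kappa_v(\varphi)$, where $f$ is the boundary map of $\varphi$. Consequently, the classes all of whose slopes are positive form a finite-index subgroup of $\mathrm{QI}(G)$. For such a class, the $\tau_w$ are trivial, so the automorphism \eqref{eq:Theta} is the conjugation by the element $w\xi \mapsto f(w)\xi^{q_w^{-1}}$ of $\mathcal{A}$. Thus $\mathcal{A}$ has finite index. Finally, $G$ is generated by bounded automata, so it is amenable \cite{BV,BKN}. The group $\mathcal{A}$ is an increasing union of finite extensions of powers of $G$, so it is countable and amenable.
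\end{proof}

\noindent
We conclude with two questions. Our estimates use the fact that the $p$ cycles of $Y^n$ meet at one point, and that their lengths are comparable to the diameter of the Schreier graph. This fails for the airplane polynomial, for which the corresponding cycles are far apart.

\begin{question}
Let $G$ be the iterated monodromy group of a hyperbolic post-critically finite quadratic polynomial other than $z^2$. Is every quasi-isometry of $G$ at finite distance from a commensuration? Does the quasi-isometry class of $G$ determine the kneading sequence of the polynomial?
\end{question}

\noindent
The endomorphism $\sigma$ embeds the Basilica group into a finitely presented amenable group, namely the corresponding ascending HNN extension \cite{BV}.

\begin{question}
Which finitely generated groups are quasi-isometric to this HNN extension?
\end{question}

\end{document}
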